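\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{define}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbb E}
\newcommand{\sE}{\mathsf E}
\newcommand{\sD}{\mathsf D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}

\begin{document}

\title{Dirac and colour-bias thresholds for Steiner systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Minimum codegree $(1/2+o(1))n$ forces a perfect matching in an $n$-vertex $k$-uniform hypergraph and, when $k\geq 3$, a perfect matching of significant colour-bias. We extend both facts to designs. For all $1\leq t<k$, with at most $18$ exceptional pairs, we prove that the minimum codegree threshold for forcing a Steiner system with parameters $(t,k,n)$ is $(1-2^{-t}+o(1))n$. The case of Steiner triple systems confirms a conjecture of Lee. For $k\geq 2t+2$, the same condition forces a Steiner system of significant colour-bias in every $r$-colouring of the edges.
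\end{abstract}
\maketitle

\section{Introduction}
Let $1\leq t<k$. A \emph{$(t,k)$-Steiner system} in a $k$-uniform hypergraph (or \emph{$k$-graph}) $H$ is a collection of edges of $H$ that covers every $t$-element subset of $V(H)$ exactly once. The case $t=1$ is that of perfect matchings, and the case $(t,k)=(2,3)$ is that of Steiner triple systems. Such a system can exist only if $n:=|V(H)|$ is \emph{admissible}, meaning that
\[
\lambda_j:=\binom{n-j}{t-j}\Big/\binom{k-j}{t-j}
\]
is an integer for every $0\leq j\leq t$. The system then has $\lambda_0$ edges, and every $j$-set lies in $\lambda_j$ of them. Keevash~\cite{keevash} proved that admissibility is sufficient when $H$ is complete and $n$ is large; see~\cite{gklo, dp} for other proofs.

The \emph{minimum codegree} $\delta_{k-1}(H)$ is the largest $d$ such that every $(k-1)$-set of vertices lies in at least $d$ edges. Let $s_{t,k}$ be the infimum of those $s$ such that, for all sufficiently large admissible $n$, every $n$-vertex $k$-graph $H$ with $\delta_{k-1}(H)\geq sn$ contains a $(t,k)$-Steiner system.

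Dirac's theorem gives $s_{1,2}=1/2$. K\"uhn and Osthus~\cite{ko} showed that $s_{1,k}=1/2$ for every $k$, and R\"odl, Ruci\'nski and Szemer\'edi~\cite{rrs} found the exact bound. The perfect matching problem for other types of degree has recently been settled asymptotically via Feige's inequality; see~\cite{ms}. Much less is known when $t\geq 2$. Lee~\cite{lee} proved that $3/4\leq s_{2,3}<0.88$ and conjectured that $s_{2,3}=3/4$. Zheng~\cite{zheng} lowered the upper bound to $0.858$. We know of no pair with $t\geq 2$ for which $s_{t,k}$ had been determined. (Nash-Williams' conjecture, proved in~\cite{dp2}, concerns a different problem, in which one decomposes an incomplete graph and may use any of its triangles.)

\smallskip

In the \emph{colour-bias} version of such a problem, the edges of $H$ are $r$-coloured, and one wants a structure with significantly more than a $1/r$-proportion of its edges in one colour. For perfect matchings in graphs this requires a larger minimum degree than existence does~\cite{bcjp}. In hypergraphs it does not.

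\begin{thm}[Balogh, Treglown and Z\'arate-Guer\'en~\cite{btz}; Gishboliner, Glock and Sgueglia~\cite{ggs}]\label{old}
For all $k\geq 3$, $r\geq 2$ and $\eta>0$ there is a $\gamma>0$ such that, for large $n\in k\mathbb N$, every $r$-coloured $n$-vertex $k$-graph $H$ with $\delta_{k-1}(H)\geq (1/2+\eta)n$ has a perfect matching with at least $(1/r+\gamma)n/k$ edges of one colour.
\end{thm}

The paper~\cite{btz} treats minimum $\ell$-degree for every $\ell\geq 2$, and vertex degree was handled in~\cite{han}. Colour-bias for designs was introduced by Gishboliner, Glock and Sgueglia~\cite{ggs2}, who considered Steiner triple systems in the complete $3$-graph.

\smallskip

Our main result is a Dirac-type version of the existence theorem for designs. Call the pair $(t,k)$ \emph{exceptional} if
\[
k=t+1 \text{ and } 3\leq t\leq 16, \qquad\text{or}\qquad k=t+2 \text{ and } 3\leq t\leq 6.
\]

\begin{thm}\label{main}
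Let $1\leq t<k$. If $(t,k)$ is not one of the $18$ exceptional pairs, then
\[
s_{t,k}=1-2^{-t}.
\]
For the exceptional pairs, $1-2^{-t}\leq s_{t,k}\leq 1-\frac23\cdot 2^{-t}$.
\end{thm}

In particular $s_{2,k}=3/4$ for every $k\geq 3$, which proves Lee's conjecture. We expect the formula to hold for the exceptional pairs too, but we do not prove this. Our second result extends Theorem~\ref{old} to designs of every strength.

\begin{thm}\label{bias}
Let $t\geq 1$ and $k\geq 2t+2$, or let $t\geq 3$ and $k=2t+1$. For all $r\geq 2$ and $\eta>0$ there is a $\gamma>0$ such that the following holds for all sufficiently large admissible $n$. If $H$ is an $n$-vertex $k$-graph with
\[
\delta_{k-1}(H)\geq (1-2^{-t}+\eta)n,
\]
then for every $r$-colouring of its edges, $H$ contains a $(t,k)$-Steiner system with at least $(1/r+\gamma)\lambda_0$ edges of one colour.
\end{thm}

Some restriction on $k$ is necessary, as we show in Section~\ref{sec:conc}. The constant $1-2^{-t}$ is best possible in both theorems because of the following parity obstruction. It generalises the standard one for perfect matchings and Lee's construction for triple systems.

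\begin{prop}\label{lower}
For all $1\leq t<k$ and every admissible $n\geq k$, there is an $n$-vertex $k$-graph $H$ with $\delta_{k-1}(H)\geq (1-2^{-t})n-k-t$ and no $(t,k)$-Steiner system.
\end{prop}
\begin{proof}
Let $|V|=n$. Given $z=(z_1,\dots,z_t):V\to\mathbb F_2^t$, let $H_z$ consist of the $k$-sets $Q$ with $\sum_{v\in Q}z(v)\neq(1,\dots,1)$. Modulo $2$, the number of members of a Steiner system $\mathcal S$ on $V$ that are not in $H_z$ is
\[
\sum_{Q\in\mathcal S}\ \prod_{i=1}^t\ \sum_{v\in Q}z_i(v)
=\sum_{v_1,\dots,v_t\in V}\lambda_{|\{v_1,\dots,v_t\}|}\,z_1(v_1)\cdots z_t(v_t).
\]
The right hand side does not depend on $\mathcal S$. Start with a map $z$ whose fibres have size at most $\lceil n/2^t\rceil$, and fix distinct $u_1,\dots,u_t\in V$. As a function of the $t$ values $z_i(u_i)$, the right hand side is a multilinear polynomial with leading coefficient $\lambda_t=1$. We can therefore change these values to make it equal to $1$. Then $H_z$ has no Steiner system, and the fibres of $z$ have size at most $n/2^t+t+1$.
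\end{proof}

{\noindent\bf Notation.} We identify a hypergraph with its edge set, and write $S+v$ for $S\cup\{v\}$. For a $t$-graph $G$, let $\overline G$ be its complement and $\Delta(G)$ the largest number of edges containing a $(t-1)$-set. A \emph{clique} of $G$ is a vertex set all of whose $t$-subsets are in $G$. A \emph{decomposition} of $G$ is a family of $k$-element cliques covering each edge of $G$ exactly once. We call $G$ \emph{divisible} if for all $0\leq j<t$, every $j$-set lies in a multiple of $\binom{k-j}{t-j}$ edges. For a real function $f$ on a family of $k$-sets and a $t$-set $T$, put $\partial f(T):=\sum_{Q\supseteq T}f(Q)$. We write $f^+$ and $f^-$ for the positive and negative parts of $f$. Constants in a hierarchy $a\ll b$ are chosen from right to left, and may always depend on $k$.

\section{Preliminaries and useful results}
\subsection{Proof overview and key definitions}
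There are two main tasks. The first is to find a \emph{fractional} Steiner system in $H$. By linear programming duality, this reduces to a question about functions on a product $\Omega=\Omega_1\times\dots\times\Omega_k$ of non-empty finite sets. A \emph{line} in $\Omega$ is obtained by fixing all coordinates but one. A function $g:\Omega\to\mathbb R$ has \emph{degree at most $t$} if it is a sum of functions that each depend on at most $t$ coordinates.

\begin{define}
A number $\beta>0$ is \emph{$(t,k)$-safe} if the following holds for every such $\Omega$. Whenever $g$ has degree at most $t$ and is negative on at most a $\beta$-proportion of each line, we have $\sum_{x\in\Omega}g(x)\geq 0$.
\end{define}

In Section~\ref{sec:frac} we prove that $2^{-t}$ is safe for all non-exceptional pairs. From this we obtain fractional systems that have small weights and survive the deletion of a sparse set of $t$-sets.

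The second task is to overcome divisibility obstructions, and this is where the value $2^{-t}$ is needed. In Section~\ref{sec:abs} we construct a gadget that simulates an arbitrary $k$-set using only edges of $H$. With it we can transfer to $H$ an absorbing structure built in the complete hypergraph.

For Theorem~\ref{bias} we follow the strategy of~\cite{btz}: either many local switches alter the colour profile, or the colouring is rigid. Here rigidity means that a colour class has degree at most $t$, and this forces $H$ to be almost monochromatic.

\subsection{Tools for the proofs}
We use three results from the literature. The first is the refined omni-absorber theorem.

\begin{thm}[Delcourt and Postle~\cite{dp}]\label{omni}
For all $k>t\geq 1$ there is a $C_0$ such that the following holds for large $n$. Let $X$ be a $t$-graph on an $n$-set $V$ with $\Delta(X)\leq n/C_0$. Then there are a $t$-graph $A$ on $V$, edge-disjoint from $X$, and a family $\cF$ of $k$-element cliques of $X\cup A$ such that:
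\begin{itemize}
\item $\Delta(A)\leq C_0\max\{\Delta(X),n^{1-1/t}\log n\}$;
\item every $t$-set lies in at most $C_0$ members of $\cF$;
\item for every divisible $L\subseteq X$, some subfamily of $\cF$ is a decomposition of $L\cup A$.
\end{itemize}
\end{thm}

\begin{thm}[Ehard, Glock and Joos~\cite{egj}]\label{nibble}
For all $q\geq 2$ and $0<\delta<1$ there is an $\eps>0$ such that the following holds for large $D$. Let $\mathcal H$ be a $q$-graph with at most $\exp(D^{\eps^2})$ edges, in which each vertex lies in at most $D$ edges and each pair in at most $D^{1-\delta}$ edges. Let $\mathcal W$ be a family of at most $\exp(D^{\eps^2})$ sets of edges, each of size at least $D^{1+\delta}$. Then $\mathcal H$ has a matching $\mathcal M$ with $|\mathcal M\cap W|=(1\pm D^{-\eps})|W|/D$ for all $W\in\mathcal W$.
\end{thm}

A function on $\binom{[M]}{k}$ has \emph{degree at most $t$} if it agrees with a polynomial of degree at most $t$ in the indicator variables of the $M$ points.

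\begin{thm}[Filmus~\cite{filmus}]\label{junta}
For every $t\geq 1$ there is a $j(t)$ such that the following holds. If $k\geq 2t$, $M\geq 2k$ and $g:\binom{[M]}k\to\{0,1\}$ has degree at most $t$, then there is a set $J$ of at most $j(t)$ points such that $g(Q)$ depends only on $Q\cap J$.
\end{thm}

We also need a routine random greedy embedding lemma.

\begin{lem}\label{greedy}
Let $1/n\ll\sigma\ll c,\rho,1/h$. Let $F$ be an $h$-vertex $t$-graph and let $R\subseteq V(F)$ contain no edge of $F$. Let $Y$ be a $t$-graph on an $n$-set $V$ with $\Delta(Y)\leq\sigma n$, and let $\mathcal R$ be a family of $|R|$-subsets of $V$ such that every $(t-1)$-set lies in at most $\sigma n$ of them. For each $Q\in\mathcal R$, suppose we are given at least $cn^{h-|R|}$ injections $V(F)\to V$ that extend a fixed bijection $R\to Q$. Then we can choose one injection for each $Q$ so that the images of $F$ are edge-disjoint from each other and from $Y$, and their union $U$ satisfies $\Delta(U)\leq\rho n$.
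\end{lem}
\begin{proof}
We may assume $\sigma\leq\rho\leq c/2^{h+2}$. Treat the sets $Q$ in turn. Each time, choose uniformly among the given injections that avoid $Y$ and the edges used so far. Stop if the used edges violate the degree bound. Every edge of $F$ has a vertex outside $R$, so at each step at most $2^h\cdot 2\rho n\cdot n^{h-|R|-1}\leq cn^{h-|R|}/2$ injections are excluded.

Fix a $(t-1)$-set $S$. Given the past, the image chosen for $Q$ contains $S$ with probability at most $(2h^t/c)n^{-|S\setminus Q|}$. At most $2^t\sigma n^{t-j}$ sets $Q\in\mathcal R$ have $|S\cap Q|=j$. So these bounds sum to at most $2t(2h)^t\sigma n/c$. By Chernoff's inequality, $S$ lies in more than $\rho n/h$ images with probability $e^{-\Omega(n)}$. Each image has at most $h$ edges containing $S$, and a union bound over $S$ completes the proof.
\end{proof}

\section{Fractional Steiner systems}\label{sec:frac}
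\subsection{Functions of low degree}

\begin{lem}\label{safe}
Let $1\leq t<k$. Then $\frac23\cdot2^{-t}$ is $(t,k)$-safe. If $(t,k)$ is not exceptional, then $2^{-t}$ is $(t,k)$-safe.
\end{lem}
\begin{proof}
A $(t,k)$-safe number is also $(t,k+1)$-safe, as we may fix the last coordinate and then sum over it. So it suffices to treat the cases below.

Give $\Omega$ the uniform probability measure and put $\langle f,f'\rangle:=\Ex ff'$. Let $g$ have degree at most $t$ and be negative on at most a $\beta$-proportion of each line. We must show that $\Ex g\geq 0$.

\medskip
\noindent{\bf Case 1: $(t,k)=(2,3)$ and $\beta=1/4$.}
By duplicating points we may assume $\Omega_1=\Omega_2$. In this case $|\cdot|$ denotes the normalised size of a subset of $\Omega_1$. Write
\[
g(a,b,x)=w(a,b)+u_x(a)+v_x(b).
\]
Apply duality for the minimum-cost perfect matching problem with costs $w$. After relabelling $\Omega_2$ and moving functions of $a$ and of $b$ from $w$ into $u_x$ and $v_x$, we may assume that $w\geq0$ and that $w(a,a)=0$ for all $a$. Put $A_x:=\{a:g(a,a,x)<0\}$. We claim that, for every $x$,
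\begin{equation}\label{repair}
-\Ex_a u_x(a)-\Ex_b v_x(b)\leq 2\,\Ex_{a,b}\big[(1_{A_x}(a)+1_{A_x}(b))\,w(a,b)\big].
\end{equation}
Each $a$ lies in $A_x$ for at most a quarter of all $x$. So the average over $x$ of the right hand side is at most $\Ex w$, and \eqref{repair} implies $\Ex g\geq 0$.

To prove \eqref{repair}, fix $x$. For $y\in\mathbb R$ let
\[
X_y:=\{a:u_x(a)<-y\},\qquad Y_y:=\{b:v_x(b)<y\},\qquad \sigma_y:=|X_y|+|Y_y|-1.
\]
The left hand side of \eqref{repair} equals $\int\sigma_y\,dy$. Let $Z_y$ be the set of $(a,b)\in X_y\times Y_y$ with $g(a,b,x)\geq0$. If $g(a,b,x)\geq 0$, then the set of $y$ with $(a,b)\in Z_y$ has length $(-u_x(a)-v_x(b))^+\leq w(a,b)$. Hence it suffices to show, for every $y$, that
\[
\sigma_y\leq 2\,\Ex_{a,b}\big[(1_{A_x}(a)+1_{A_x}(b))1_{Z_y}(a,b)\big].
\]
We may assume $\sigma_y>0$. We have $X_y\cap Y_y\subseteq A_x$ and $|X_y\cap Y_y|\geq\sigma_y$. By the condition on lines, the expectation is therefore at least
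\[
\sigma_y(|Y_y|-1/4)+\sigma_y(|X_y|-1/4)\geq\sigma_y/2,
\]
as required.

\medskip

The other cases use the following notation. Let $\sE_J$ be the operator that averages over the coordinates in $J\subseteq[k]$, and let $\sD_J:=\prod_{i\in J}(I-\sE_i)$. These are commuting orthogonal projections, and $\|\sD_Jf\|_\infty\leq2^{|J|}\|f\|_\infty$. Let $\phi$ be the indicator of $\{g<0\}$, so that $0\leq\sE_J\phi\leq\beta$ for all $J\neq\emptyset$. Put $P:=\Ex g^+$ and $N:=\Ex g^-=-\langle\phi,g\rangle$. Our aim is to show $N\leq P$. Call $\psi$ a \emph{substitute} if $\langle\psi,g\rangle=\langle\phi,g\rangle$. In that case
\begin{equation}\label{sub}
N=\langle\psi,g^-\rangle-\langle\psi,g^+\rangle.
\end{equation}
If a substitute takes values in $[-a,1-a]$ for some $a>0$, then \eqref{sub} gives $N\leq(1-a)N+aP$, and we are done.

\medskip
\noindent{\bf Case 2: $\beta=2^{-t}$, and either $k=t+3$, $t\geq3$, or $k=t+2$, $t\geq7$.}
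Let $(d,\ell):=(3,6)$ in the first situation and $(d,\ell):=(7,9)$ in the second. Let $\mathsf A_j$ be the average of $\sE_J$ over all $j$-subsets $J$ of $[\ell]$. For $R\subseteq S\subseteq[\ell]$, the proportion of these $J$ with $J\cap S=R$ is a polynomial in $j$ of degree $|S|$. So if $f$ depends on at most $d$ of the first $\ell$ coordinates, then $\mathsf A_jf$ is a polynomial in $j$ of degree at most $d$. Such an $f$ is therefore annihilated by
\[
\mathsf T_0:=\mathsf A_0-3\mathsf A_1+\tfrac52\mathsf A_2-\mathsf A_5+\tfrac12\mathsf A_6
\qquad\text{or}\qquad
\mathsf T_0:=\sum_{j=0}^9(-1)^j\binom9j\Big(1-\frac j5\Big)\mathsf A_j,
\]
respectively. The absolute values of the coefficients sum to $8$ and $126$, so to at most $2^d$.

Put $\mathsf T:=\mathsf T_0\sD_{[k]\setminus[\ell]}$. Since $k-\ell=t-d$, a function of at most $t$ coordinates either omits a coordinate of $[k]\setminus[\ell]$ or involves at most $d$ coordinates of $[\ell]$. Thus $\mathsf Tg=0$. Also $\mathsf T=I+\sum_{J\neq\emptyset}c_J\sE_J$ with $\sum|c_J|\leq2^t-1$. So $\phi-\mathsf T\phi$ is a substitute. Its values lie in an interval that contains $0$ and has length at most $(2^t-1)\beta<1$. This settles Case~2.

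\medskip

From now on $k=t+1$. Define
\[
\alpha_i:=\frac{\sE_i\phi}{\beta}\quad(i=1,2),\qquad \mu:=\frac{\sE_{\{1,2\}}\phi}{\beta},\qquad \theta:=\frac{\mu-1/2}{\max\{\mu,1-\mu\}^2},
\]
\[
v:=\beta\big(\alpha_1+\alpha_2-\mu+\theta(\alpha_1-\mu)(\alpha_2-\mu)\big).
\]
Then $\sE_iv=\sE_i\phi$ for $i=1,2$. Moreover,
\begin{equation}\label{vrange}
-\beta/2\leq v\leq3\beta/2.
\end{equation}
Indeed, replacing $\alpha_1,\alpha_2,\mu$ by $1-\alpha_1,1-\alpha_2,1-\mu$ turns $v$ into $\beta-v$, so we may assume $\mu\geq1/2$. For fixed $\mu$, the expression $v/\beta$ is bilinear in $(\alpha_1,\alpha_2)\in[0,1]^2$. At the corners it takes the values $-1/2$, $(1-\mu)/(2\mu)$ and $2-\mu+\theta(1-\mu)^2\in[1,3/2]$.

\medskip
\noindent{\bf Case 3: $k=2$ and $\beta=1/2$.}
Here $v$ is a substitute with values in $[-1/4,3/4]$.

\medskip
\noindent{\bf Case 4: $k\geq3$ and $\beta=\frac23\cdot2^{-t}$.}
Let $O:=\{3,\dots,k\}$. Every $\sE_i$ annihilates $\sD_O(\phi-v)$, so this function is orthogonal to $g$. Hence
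\[
\psi:=\phi-\sD_O(\phi-v)=\sum_{i=3}^k\sD_{\{3,\dots,i-1\}}\sE_i\phi+\sD_Ov
\]
is a substitute. Since $\sD_S$ annihilates constants when $S\neq\emptyset$, we may subtract $\beta/2$ from $v$, and from $\sE_i\phi$ for $i\geq4$. By \eqref{vrange} this gives
\begin{equation}\label{psi}
\psi=\sum_{j=0}^{k-2}\sD_{S_j}u_j,\qquad |S_j|=j,\qquad \|u_j\|_\infty\leq
\begin{cases}\beta&\text{if }j\in\{0,k-2\},\\ \beta/2&\text{otherwise.}\end{cases}
\end{equation}
It follows that $\|\psi\|_\infty\leq3\cdot2^{k-3}\beta=1/2$, as required.

\medskip
\noindent{\bf Case 5: $k\geq18$ and $\beta=2^{-t}=2^{1-k}$.}
Define $\psi$ as in Case~4. Now we have only $\|\psi\|_\infty\leq3/4$, but we can show that $\psi$ is almost orthogonal to $g^-$. Since $\sD_{[k]}g=0$,
\begin{equation}\label{second}
\langle\psi,g^-\rangle=-\langle\phi\psi,g\rangle=-\langle(I-\sD_{[k]})(\phi\psi),g\rangle\leq\tau(P+N),
\qquad \tau:=\sum_{J\neq\emptyset}\|\sE_J(\phi\psi)\|_\infty.
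\end{equation}

Let $J\neq\emptyset$ and $R\subseteq J$, and fix the coordinates outside $J$. We have $\phi-\sD_R\phi=\sum_{i\in R}\sD_{R\cap[i-1]}\sE_i\phi$. The summands are orthogonal, and each has $L^2$-norm at most $\beta$. By the Cauchy--Schwarz inequality, $\sE_J|\sD_R\phi|\leq(1+\sqrt k)\beta$. As $\sD_R$ is self-adjoint on functions of the coordinates in $J$, for any $S$ and $u$ we obtain
\[
|\sE_J(\phi\,\sD_Su)|=|\sE_J(\sD_{S\cap J}\phi\cdot\sD_{S\setminus J}u)|\leq(1+\sqrt k)\beta\,2^{|S\setminus J|}\|u\|_\infty.
\]
Now $\sum_{J\subseteq[k]}2^{|S\setminus J|}=2^k(3/2)^{|S|}$, and \eqref{psi} gives $\sum_j(3/2)^j\|u_j\|_\infty\leq2\beta(3/2)^{k-2}$. Therefore
\[
\tau\leq(1+\sqrt k)\beta^22^{k+1}(3/2)^{k-2}=\frac{32}9(1+\sqrt k)\Big(\frac34\Big)^k<\frac18.
\]
The last inequality holds at $k=18$, and its left hand side decreases from there on. By \eqref{sub} and \eqref{second} we have $N\leq\frac18(P+N)+\frac34P$, that is, $N\leq P$.
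\end{proof}

\subsection{Robust fractional systems}
We first record a form of safety in which the demands may be perturbed.

\begin{lem}\label{local}
Let $\beta$ be $(t,k)$-safe and let $|\Omega_1|=\dots=|\Omega_k|=m$. Suppose that $B\subseteq\Omega$ has at most $\beta m-2$ points on each line, and that $\psi:\Omega\to\mathbb R$ satisfies $\sum_x|\psi(x)|\leq1$. Then there is an $f:\Omega\to[0,\infty)$ that vanishes on $B$ and has the same marginal as $1+\psi$ on every set of $t$ coordinates.
\end{lem}
\begin{proof}
By Farkas' lemma, it suffices to show that $\sum_xg(x)(1+\psi(x))\geq0$ whenever $g$ has degree at most $t$ and is non-negative outside $B$. Fix $z\in\Omega$ and $\sigma\in\{-1,1\}^k$. Delete $z_i$ from $\Omega_i$ if $\sigma_i=-1$, and duplicate it if $\sigma_i=1$. In the new product, $g$ is negative on at most a $\beta$-proportion of each line. So
\[
\sum_{x\in\Omega}g(x)\prod_{i=1}^k\big(1+\sigma_i1[x_i=z_i]\big)\geq0.
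\]
Averaging over all $\sigma$ with a given value of $\prod_i\sigma_i$ yields $\sum_xg(x)\pm g(z)\geq0$. Thus $\sum_xg(x)\geq\|g\|_\infty$, and the lemma follows.
\end{proof}

The next proof averages over bounded random samples, an idea used for fractional decompositions in~\cite{dlp}. It also uses the edge gadgets of Barber, K\"uhn, Lo, Montgomery and Osthus~\cite{bklmo}.

\begin{lem}\label{frac}
Let $\beta$ be $(t,k)$-safe and $\eta>0$. There are $c,C>0$ such that the following holds for large $n$. Let $H$ be a $k$-graph on an $n$-set $V$ with $\delta_{k-1}(H)\geq(1-\beta+\eta)n$. Let $G$ be a $t$-graph on $V$ with $\Delta(\overline G)\leq cn$, and let $d:G\to[1-c,1+c]$. Then there is an $f:H\to[0,Cn^{t-k}]$, supported on cliques of $G$, with $\partial f(T)=d(T)$ for all $T\in G$.
\end{lem}
\begin{proof}
Choose $1/n\ll c\ll1/m\ll\eta$. Let $\mathcal K$ be the set of $k$-element cliques of $G$, and let $D:=\binom{n-t}{k-t}$.

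\begin{claim}
There is a $\pi:\mathcal K\to\mathbb R$ with $|\pi-1|\leq m^{-k}/4$ and $\partial\pi=Dd$ on $G$.
\end{claim}
For $T\in G$, put $e(T):=d(T)-|\{Q\in\mathcal K:T\subseteq Q\}|/D$. Then $|e(T)|=O_k(c)$. The inclusion matrix of the $t$-subsets and $k$-subsets of a $(k+t)$-set is invertible~\cite{gottlieb}. So for each $(k+t)$-set $Z\supseteq T$ there is a function $\gamma_{T,Z}$ on $\binom Zk$, bounded by $O_k(1)$, such that $\partial\gamma_{T,Z}$ is the indicator of $T$. Let $\gamma_T$ be the average of $\gamma_{T,Z}$ over the $(k+t)$-element cliques $Z\supseteq T$ of $G$, of which there are at least $\frac12\binom{n-t}k$. Set $\pi:=1+D\sum_Te(T)\gamma_T$. Then $\partial\pi=Dd$. Each $k$-set lies in at most $n^t$ sets $Z$, so $|\pi-1|=O_k(c)$. This proves the claim.

\smallskip

A \emph{box} is a $k$-tuple of disjoint $m$-subsets of $V$. Its \emph{cells} are the $k$-sets meeting each part once, and we view them as the points of a product set. A box is \emph{good} if all its cells are in $\mathcal K$ and each of its lines has at most $\beta m-2$ cells outside $H$. Every $k$-set is a cell of the same number $\nu$ of boxes. Let $b(Q)$ be the proportion of the boxes with cell $Q$ that are good. For $Q\in\mathcal K$, Hoeffding's inequality and a union bound give
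\[
1-b(Q)\leq km^{k-1}e^{-\eta^2m/10}+2(km)^tc\leq m^{-k}/4.
\]
Hence $\psi:=\pi/b-1$ satisfies $|\psi|\leq m^{-k}$ on $\mathcal K$.

For each good box $\mathcal B$, Lemma~\ref{local} gives a function $f_{\mathcal B}\geq0$ on the cells of $\mathcal B$ that lie in $H$. It satisfies $\partial f_{\mathcal B}=\partial\big((1+\psi)|_{\mathcal B}\big)$, and its total mass is at most $2m^k$. Put $f:=(D\nu)^{-1}\sum_{\mathcal B}f_{\mathcal B}$. Then $\partial f=D^{-1}\partial(b(1+\psi))=D^{-1}\partial\pi=d$, and $f\leq2m^k/D$.
\end{proof}

\section{Absorbers}\label{sec:abs}
For this section we allow $t=0$ in the definitions. A family of $k$-sets is a \emph{packing} if no $t$-set lies in two of its members.

\begin{define}
A \emph{$t$-trade} is a pair $(\cP,\cN)$ of disjoint packings that cover the same $t$-sets. It is a \emph{$t$-absorber for $Q$} if $Q\in\cN$ and any two members of $\cP\cup\cN$ share at most $t$ vertices. The \emph{body} of the absorber is the $k$-graph $(\cP\cup\cN)\setminus\{Q\}$.
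\end{define}

\begin{define}
Let $F$ be a $k$-graph and let $R\subseteq V(F)$. The pair $(F,R)$ is \emph{$\beta$-universal} if for every $\eta>0$ there is a $c>0$ such that the following holds for large $n$. In every $n$-vertex $k$-graph $H$ with $\delta_{k-1}(H)\geq(1-\beta+\eta)n$, every injection $R\to V(H)$ extends to at least $cn^{|V(F)\setminus R|}$ embeddings of $F$.
\end{define}

Universality is preserved by deleting edges. It is also preserved by the following two operations, since non-injective maps are negligible in the counts.
\begin{itemize}
\item[(U1)] If $(F,R)$ and $(F',R')$ are $\beta$-universal and $V(F)\cap V(F')=R'$, then so is $(F\cup F',R)$.
\item[(U2)] If $(F,R)$ is $\beta$-universal, then it remains so when a vertex outside $R$ is replaced by several copies of itself. This follows from Jensen's inequality.
\end{itemize}

Building absorbers by induction through links goes back to~\cite{gklo}, and the algebraic trade below is of the kind used in~\cite{keevash}. The new point is that each step of our induction only halves $\beta$.

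\begin{lem}\label{absorber}
For all $k>t\geq0$, a $k$-set $Q$ has a $t$-absorber whose body $F$ is such that $(F,Q)$ is $2^{-t}$-universal.
\end{lem}
\begin{proof}
We use induction on $t$. For $t=0$, take $\cN=\{Q\}$ and let $\cP$ consist of one $k$-set disjoint from $Q$. Now let $t\geq1$, and let universal mean $2^{-t}$-universal. The lemma is the special case of the following claim in which $F$ has no edges and $V(F)=R=B=Q$.

\begin{claim}
Let $(F,R)$ be universal. Let $B\subseteq V(F)$ be a $k$-set that is an edge of $F$ or meets $R$. Then $B$ has a $t$-absorber, whose vertices outside $B$ are new, such that adding its body to $F$ leaves $(F,R)$ universal.
\end{claim}

We prove the claim by induction on $|B\cap R|$. Suppose first that $B\cap R=\emptyset$, so that $B$ is an edge. Take a prime $p\geq k$ and distinct $a_1,\dots,a_k\in\mathbb F_p$. By (U2) we may replace the $i$th vertex of $B$ by the set $\{a_i\}\times\mathbb F_p$, with $(a_i,0)$ playing the role of the original vertex. Each polynomial $q$ defines an edge $\{(a_i,q(a_i)):i\in[k]\}$. Let $\cN$ arise from the polynomials of degree less than $t$, and $\cP$ from the monic polynomials of degree $t$. By interpolation, $(\cP,\cN)$ is a $t$-absorber for $B$.

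Now let $x\in B\cap R$ and $S:=B\setminus\{x\}$. By induction on $t$, the $(k-1)$-set $S$ has a $(t-1)$-absorber $(\cP_0,\cN_0)$ whose body $F_0$ is $2^{1-t}$-universal with root set $S$. Take its vertices outside $S$ to be new, and let $y$ be another new vertex. Writing $x*\cP_0:=\{S'+x:S'\in\cP_0\}$, and so on, define
\[
\cP_1:=(x*\cP_0)\cup(y*\cN_0),\qquad\cN_1:=(x*\cN_0)\cup(y*\cP_0).
\]
This is a $t$-trade with $B\in\cN_1$. Indeed, the two sides cover the same $t$-sets through $x$ or $y$, once each, because $(\cP_0,\cN_0)$ is a $(t-1)$-trade. The other $t$-sets covered by either side are the $t$-subsets of members of $\cP_0\cup\cN_0$. No such set occurs twice, since these members share at most $t-1$ vertices. For the same reason, two members of $\cP_1\cup\cN_1$ that contain $x$ share at most $t$ vertices.

Let $F_1:=(\cP_1\cup\cN_1)\setminus\{B\}$. Then $(F_1,B)$ is universal. To see this, fix an image of $B$ in $H$, and choose $y$ with $S+y\in H$ in at least $n/2$ ways. The $(k-1)$-sets that form an edge of $H$ with both $x$ and $y$ make up a $(k-1)$-graph of minimum codegree at least $(1-2^{1-t}+2\eta)n-O(1)$. We embed $F_0$ in this $(k-1)$-graph. By (U1), $(F\cup F_1,R)$ is universal.

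Every $B'\in F_1$ containing $y$ has $B'\cap R\subseteq S\cap R$. So we can apply the claim to these edges one after another. For each of them we obtain an absorber $(\cP',\cN')$ with $B'\in\cN'$, whose vertices outside $B'$ are private to it. Remove $B'$ from its side of the trade $(\cP_1,\cN_1)$, add $\cP'$ to that side, and add $\cN'\setminus\{B'\}$ to the other side. This adds the same $t$-sets to both sides, and each of them contains a private vertex. So we still have a trade.

After all these replacements, the surviving members of $\cP_1\cup\cN_1$ all contain $x$. A member coming from the absorber for $B'$ meets any set outside that absorber only within $B'$, and hence in at most $t$ vertices. So the final trade is a $t$-absorber for $B$. This proves the claim and the lemma.
\end{proof}

We can now turn fractional systems into integral ones. The framework is that of~\cite{dp}.

\begin{lem}\label{round}
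Let $1/n\ll\eps,1/C,\rho,\eta$, with $n$ admissible. Let $H$ be a $k$-graph on an $n$-set $V$ with $\delta_{k-1}(H)\geq(1-2^{-t}+\eta)n$. Then there is a $t$-graph $G$ on $V$ with $\Delta(\overline G)\leq\rho n$ and the following property. Let $H'\subseteq H$, and let $f:H\to[0,Cn^{t-k}]$ be such that $\partial f$ is the indicator of $G$. Then $H$ contains a $(t,k)$-Steiner system with at least $\sum_{Q\in H'}f(Q)-\eps n^t$ edges in $H'$.
\end{lem}
\begin{proof}
We may assume $\rho\leq1/2$. Choose $1/n\ll\sigma\ll p\ll\rho,\eta$. Let $X$ contain each $t$-set independently with probability $p$. By Chernoff's inequality we may fix $X$ so that $\Delta(X)\leq2pn$ and the following holds. For every $S\subseteq V$ with $t\leq|S|<k$, there are at least $p^{\binom kt}n/3$ vertices $v\notin S$ such that all $t$-subsets of $S+v$ containing $v$ lie in $X$, and such that $S+v\in H$ if $|S|=k-1$. Hence every $t$-set lies in $\Omega_p(n^{k-t})$ edges of $H$ whose other $t$-subsets are all in $X$.

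Apply Theorem~\ref{omni} to obtain $A$ and $\cF$. Then $\Delta(X\cup A)=O_k(pn)$, and each $(t-1)$-set lies in $O_k(pn)$ members of $\cF$. By Lemmas~\ref{absorber} and~\ref{greedy}, we can choose an absorber $(\cP_Q,\cN_Q)$ for every $Q\in\cF$, with its body in $H$, so that the following holds. The $t$-graphs $B_Q$ covered by $\cN_Q\setminus\{Q\}$ are edge-disjoint from each other and from $X\cup A$, and their union $U$ has $\Delta(U)\leq\rho n/2$. Let $G$ be the complement of $X\cup A\cup U$. Then $\Delta(\overline G)\leq\rho n$.

Let $f$ and $H'$ be given, and put $D:=n^{k-t}/C$. Select each $Q\in H$ independently with probability $Df(Q)$. With high probability, every $T\in G$ lies in $(1+o(1))D$ selected edges, and $D(\sum_{Q\in H'}f(Q)+o(n^t))$ selected edges are in $H'$. View the selected edges as a $\binom kt$-graph with vertex set $G$. Any two of its vertices lie in at most $n^{k-t-1}$ common edges.

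Apply Theorem~\ref{nibble} with $\delta:=1/(2k)$ and a degree bound $(1+o(1))D$. For each $(t-1)$-set $S$, put the set of selected edges containing $S$ into $\mathcal W$. Also put in the set of selected edges in $H'$, unless $\sum_{Q\in H'}f(Q)\leq\eps n^t$. We obtain a packing in $H$, consisting of cliques of $G$, with at least $\sum_{Q\in H'}f(Q)-\eps n^t$ edges in $H'$. The $t$-graph $L_0$ of uncovered edges of $G$ has $\Delta(L_0)\leq\sigma n$.

By Lemma~\ref{greedy} and the choice of $X$, we can extend the packing so that it covers $L_0$, using only edges of $H$ whose other $t$-subsets lie in $X$. Let $L\subseteq X$ be the part of $X$ that is still uncovered. Both $U$ and $A$ have decompositions (for $A$, apply Theorem~\ref{omni} to the empty subgraph of $X$). Hence so does the complement of $L$. As $n$ is admissible, $L$ is divisible.

So some $\cF'\subseteq\cF$ decomposes $L\cup A$. Add to the packing the families $\cP_Q$ for $Q\in\cF'$, and the families $\cN_Q\setminus\{Q\}$ for $Q\in\cF\setminus\cF'$. These consist of edges of $H$, and together they decompose $L\cup A\cup U$. The result is the desired Steiner system.
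\end{proof}

\section{Proofs of Theorems~\ref{main} and~\ref{bias}}

\begin{proof}[Proof of Theorem~\ref{main}]
The lower bound is Proposition~\ref{lower}. Let $\beta\leq2^{-t}$ be the $(t,k)$-safe number given by Lemma~\ref{safe}. Let $\eta>0$, and let $H$ be a $k$-graph of large admissible order $n$ with $\delta_{k-1}(H)\geq(1-\beta+\eta)n$. Take $c$ and $C$ from Lemma~\ref{frac}, and take $G$ from Lemma~\ref{round} with $\rho=c$. Lemma~\ref{frac} with $d\equiv1$ gives a function $f$ to which Lemma~\ref{round} applies. So $H$ contains a Steiner system, and $s_{t,k}\leq1-\beta$.
\end{proof}

Under the hypotheses of Theorem~\ref{bias}, the pair $(t,k)$ is not exceptional and
\begin{equation}\label{kt}
k-2t\geq2^{-t}k.
\end{equation}
The following lemma supplies the switches.

\begin{lem}\label{switch}
Assume \eqref{kt} and let $1/M\ll\eps,\eta$. Let $H$ be a $k$-graph on $[M]$ with $\delta_{k-1}(H)\geq(1-2^{-t}+\eta)M$. Let $H'\subseteq H$ be such that $H'$ and $H\setminus H'$ both have at least $\eps\binom Mk$ edges. Then there is a $\xi:H\to\mathbb R$ with $\partial\xi=0$ and $\sum_{Q\in H'}\xi(Q)=1$.
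\end{lem}
\begin{proof}
Suppose not. By linear algebra, there is a function $g(Q)=\sum_{T\in\binom Qt}w(T)$ on $\binom{[M]}k$ that equals $1$ on $H'$ and $0$ on $H\setminus H'$. Then $h:=g^2-g$ has degree at most $2t$ and vanishes on $H$. Consider
\[
q(h):=\sum_{S\in\binom{[M]}{k-1}}\Big(\sum_{Q\supseteq S}h(Q)\Big)^2.
\]
On the $j$th eigenspace of the Johnson scheme, this quadratic form has eigenvalue $(k-j)(M-k-j+1)$. The function $h$ lies in the sum of the eigenspaces with $j\leq2t$. Also, each $S$ lies in at most $(2^{-t}-\eta)M$ non-edges. Using the Cauchy--Schwarz inequality for the upper bound, we get
\[
(k-2t)(M-k-2t+1)\sum_Qh(Q)^2\leq q(h)\leq k(2^{-t}-\eta)M\sum_Qh(Q)^2.
\]
By \eqref{kt} this forces $h=0$, so $g$ takes values in $\{0,1\}$. By Theorem~\ref{junta}, $g$ is constant on the $k$-sets avoiding some set of at most $j(t)$ points. Fewer than $\eps\binom Mk$ sets meet these points, a contradiction.
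\end{proof}

\begin{proof}[Proof of Theorem~\ref{bias}]
Take $c$ and $C$ from Lemma~\ref{frac} with $\beta=2^{-t}$; we may assume $c\leq1$. Choose
\[
1/n\ll\rho\ll\kappa\ll1/M\ll\eps\ll c,1/C,\eta,1/r.
\]
Let $G$ be given by Lemma~\ref{round}, with $C+1$ and $\rho$ in the roles of $C$ and $\eps$. Call $f:H\to[0,(C+1)n^{t-k}]$ \emph{valid} if $\partial f$ is the indicator of $G$. Every valid $f$ has total weight $\lambda:=|G|/\binom kt\geq\lambda_0-\rho n^t$.

\begin{claim}
Some valid $f$ gives weight at least $\lambda/r+\kappa n^t/(4r)$ to one colour.
\end{claim}

Let red be the most frequent colour. Suppose first that at most $\eps n^k$ edges are not red. Lemma~\ref{frac} gives a valid $f$, and its red weight is at least $\lambda-(C+1)\eps n^t$. This suffices.

So we may assume that there are at least $\eps n^k$ red edges and at least $\eps n^k$ other edges. At least half of all $M$-sets $W\subseteq V(H)$ have the following three properties:
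\begin{itemize}
\item $W$ is a clique of $G$;
\item $\delta_{k-1}(H[W])\geq(1-2^{-t}+\eta/2)M$;
\item $H[W]$ has at least $\eps\binom Mk$ red edges and at least $\eps\binom Mk$ other edges.
\end{itemize}
Indeed, for a random $W$, each property fails with probability at most $1/6$, by a union bound, Hoeffding's inequality and Chebyshev's inequality respectively.

For each such $W$, Lemma~\ref{switch} gives a function $\xi_W$ on $H[W]$ with $\partial\xi_W=0$ and red weight $1$. There are only finitely many red/non-red $k$-graphs on $M$ vertices, so we may take $|\xi_W|\leq K$, where $K$ depends only on $M$. Put
\[
\xi:=\kappa n^t\binom nM^{-1}\sum_W\xi_W.
\]
Then $\xi$ is supported on cliques of $G$, has red weight at least $\kappa n^t/2$, and satisfies $|\xi|\leq\kappa KM^kn^{t-k}\leq cn^{t-k}$. Moreover $\partial\xi^+=\partial\xi^-\leq c$.

Apply Lemma~\ref{frac} with $d:=1-\partial\xi^+$ to obtain $f_0$. Both $f_0+\xi^+$ and $f_0+\xi^-$ are valid, and their red weights differ by at least $\kappa n^t/2$. So either the first has red weight at least $\lambda/r+\kappa n^t/4$, or the second has red weight at most $\lambda/r-\kappa n^t/4$. In the latter case, the second gives weight at least $\lambda/r+\kappa n^t/(4r)$ to some other colour. This proves the claim.

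\smallskip

Let $H'$ be the colour class from the claim. Lemma~\ref{round} yields a Steiner system with at least
\[
\frac{\lambda_0}r+\frac{\kappa n^t}{4r}-2\rho n^t\geq\Big(\frac1r+\frac{\kappa}{8r}\Big)\lambda_0
\]
edges in $H'$. So the theorem holds with $\gamma:=\kappa/(8r)$.
\end{proof}

\section{Concluding Remarks}\label{sec:conc}
The exceptional pairs enter our argument only through Lemma~\ref{safe}. The first of them is the case of Steiner quadruple systems, for which we have $7/8\leq s_{3,4}\leq11/12$. A positive answer to the following question would remove all of the exceptions.

\begin{question}
Is $2^{-t}$ $(t,t+1)$-safe for every $3\leq t\leq16$?
\end{question}

When $k$ is close to $t$, the colour-bias threshold can exceed the existence threshold. For $(t,k)=(1,2)$ this was shown in~\cite{bcjp}. For $(t,k)=(2,3)$, it was shown in~\cite{ggs2} that the complete $3$-graph has a $2$-colouring with no Steiner triple system of significant colour-bias, but no such $3$-colouring. The next example shows that with three colours the threshold is still larger than $s_{2,3}=3/4$.

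\begin{example}
For every large admissible $n$ there is a $3$-coloured $n$-vertex $3$-graph $H$ with $\delta_2(H)\geq23n/30-O(1)$ in which every Steiner triple system has $n^2/18+O(n)$ edges of each colour.
\end{example}
\begin{proof}
Split the vertices into four classes of size $7n/30+O(1)$ and one of size $n/15+O(1)$. Let $H$ consist of all triples not contained in a class. There are $n^2/9+O(n)$ pairs inside the classes. Colour half of them red and the rest blue. Each edge of $H$ contains at most one such pair. Give the edge the colour of that pair, or green if there is none. A Steiner triple system in $H$ has $n^2/6+O(n)$ edges, with exactly one red edge for each red pair and one blue edge for each blue pair.
\end{proof}

\begin{question}
For which $t$, $k$ and $r$ with $k\leq2t+1$ does the minimum codegree threshold for a $(t,k)$-Steiner system of significant colour-bias equal $s_{t,k}$?
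\end{question}

\end{document}
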